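\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title{Smoothing piecewise linear and other singular symplectic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every piecewise linear symplectic embedding of a convex domain is, on relatively compact subsets, a uniform limit of smooth symplectic embeddings. The result holds in all dimensions. It extends to bi-Lipschitz symplectic embeddings into arbitrary symplectic manifolds which have one-sided directional derivatives and whose singular set lies in countably many $C^1$ hypersurfaces, in particular to piecewise $C^1$ and to subanalytic ones. Hamiltonian isotopies with singularities of this type are shown to be uniform limits of smooth Hamiltonian isotopies with converging Hamiltonians. Piecewise linear symplectic geometry thus becomes a part of $C^0$ symplectic geometry.
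\end{abstract}

\section{Introduction}\label{intro}

Much of symplectic topology is stable under uniform convergence. By the work of Y.~Eliashberg and M.~Gromov (\cite{El,Gr}), a diffeomorphism which is a uniform limit of symplectomorphisms is itself symplectic. This has led to the study of homeomorphisms and flows arising as uniform limits of smooth symplectic ones (cf., e.g., \cite{OM,BO}, and \cite{Jo} for the Poisson case). A second notion of non-smooth symplectic map requires no limits: one asks that the map be piecewise linear, or merely bi-Lipschitz (cf.\ \cite{Bu}), and that its derivative be symplectic almost everywhere. The basic problem in relating the two notions is whether maps of the second kind can be uniformly approximated by smooth symplectic maps.

Work on piecewise linear symplectic geometry has mainly dealt with approximation in the opposite direction. B.~Gratza (\cite{Gra}) constructed piecewise linear symplectic approximations of smooth Hamiltonian diffeomorphisms. Polyhedral approximations of isotropic tori were obtained by F.~Jauberteau, Y.~Rollin and S.~Tapie (\cite{JRT}), and triangulations of symplectic manifolds were studied by M.~Bertelson and J.~Distexhe (\cite{BD}). As to smoothing, E.~Zehnder (\cite{Ze}) treated symplectic diffeomorphisms of class $C^1$. In dimension two every area preserving homeomorphism can be smoothed, by theorems of Y.-G.~Oh and J.-C.~Sikorav (\cite{Oh,Si}). To our knowledge, in dimensions four and higher the problem has been open even for piecewise linear maps.

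In this paper we solve it, on convex domains and in all dimensions, for a class of maps which we call \emph{piecewise regular}. This class contains the piecewise linear symplectic embeddings, as well as the bi-Lipschitz ones that are piecewise $C^1$, subanalytic, or definable in an o-minimal structure (Theorem~\ref{embthm}). For piecewise regular Hamiltonian isotopies we obtain a global result on arbitrary symplectic manifolds (Theorem~\ref{isothm}). We do not settle the case of arbitrary bi-Lipschitz maps.

The natural approach is to place the map in an isotopy and to mollify the Hamiltonian. For divergence free vector fields of bounded variation, mollified flows converge in measure by L.~Ambrosio's theorem (\cite{Am}). They need not converge uniformly, however, since a few trajectories may be held up on the singular set. We shall not attempt to prevent this. Instead, we release such trajectories by frequent short impulses and thereby remove the singular set piece by piece. Apart from Baire's theorem, two classical devices enter: the rapid switching between vector fields known from control theory (\cite{Ga}), and the dilation trick underlying the extension after restriction principle of I.~Ekeland and H.~Hofer (\cite{EH}).

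The paper is organized as follows. After fixing notation in Section~\ref{notation}, we introduce piecewise regular maps and isotopies in Section~\ref{maps}. Section~\ref{nogo} shows by an example that mollification alone can fail, and Section~\ref{preview} explains how we get around this. The construction occupies Sections~\ref{kin} and~\ref{dyn}. The smoothing theorems and their consequences are derived in Section~\ref{smoothing}.

\section{Notation}\label{notation}

Manifolds are smooth, second countable and without boundary. Lengths and distances refer to auxiliary Riemannian metrics. We write $A\Subset B$ if $A$ has compact closure in $B$. A \emph{hypersurface} is an embedded $C^1$ submanifold of codimension one, not necessarily closed. Every $C^1$ submanifold of positive codimension is contained in a countable union of hypersurfaces.

On a symplectic manifold $(M,\om)$ the Hamiltonian vector field of a function $H$ is defined by $\iota_{X_H}\om=dH$. For a time dependent function we put $H_t=H(t,\cdot)$, and $X_H$ then denotes the time dependent field $X_{H_t}$.

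A \emph{bi-Lipschitz embedding} is an injective, locally bi-Lipschitz map between manifolds of the same dimension. It is a homeomorphism onto an open set and is differentiable almost everywhere. It is called \emph{symplectic} if its derivative is symplectic almost everywhere. We will use two standard facts, both proved by mollification. The pullback of smooth forms by a locally Lipschitz map commutes with the exterior derivative in the sense of distributions. A closed, locally bounded one-form on a simply connected manifold is the differential of a locally Lipschitz function.

\section{Piecewise regular maps}\label{maps}

For a locally Lipschitz map $f$ between manifolds we denote by $\sing f$ the complement of the largest open set on which $f$ is of class $C^1$.

\begin{definition}\label{regular}
A locally Lipschitz map $f$ is called \emph{piecewise regular} if
\begin{itemize}
\item[(R1)] $\sing f$ is contained in a countable union of hypersurfaces;
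\item[(R2)] in local coordinates, the one-sided derivative
\[
f'(x;w)=\lim_{s\downarrow0}\frac{f(x+sw)-f(x)}{s}
\]
exists for every point $x$ and every vector $w$.
\end{itemize}
\end{definition}

Since $f$ is locally Lipschitz, (R2) does not depend on the coordinates. Piecewise regularity is a local property. It is preserved under composition with diffeomorphisms on either side and under products with an identity map.

\begin{example}\label{examples}
(i) Let $f$ agree, on each closed simplex of a locally finite $C^1$ triangulation, with a $C^1$ map $f_i$ defined near that simplex. Then $\sing f$ lies in the union of the simplices of positive codimension, which gives (R1). The difference quotient in (R2) is bounded and continuous in $s$. Its cluster values as $s\downarrow0$ therefore form a connected set. They lie in the finite set of the vectors $Df_i(x)w$, so the limit exists. In particular, piecewise linear maps are piecewise regular. An injective piecewise linear map between open subsets of $\R^{2n}$ is automatically a bi-Lipschitz embedding.

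(ii) A locally Lipschitz map which is definable in an o-minimal expansion of the real field satisfies (R1) by $C^1$ cell decomposition and (R2) by the monotonicity theorem (\cite[Ch.~7 and Ch.~3]{vdD}). Locally, this applies to every locally Lipschitz subanalytic map.
\end{example}

To treat Hamiltonian isotopies and dilations together, we allow for a conformal factor and for a smooth background vector field.

\begin{definition}\label{isodef}
Let $(U,\om_0)$ and $(M,\om)$ be symplectic manifolds of the same dimension, $Z$ a smooth vector field on $M$, and $J\supset[0,1]$ an open interval. A family of maps $\phi_t:U\to M$, $t\in J$, is called a \emph{piecewise regular isotopy generated by $(Z,H)$} if the following holds.
\begin{itemize}
\item[(i)] The map $\Phi(t,x)=(t,\phi_t(x))$ is a piecewise regular bi-Lipschitz embedding of $J\times U$ into $J\times M$.
\item[(ii)] $H$ is a measurable function on the image of $\Phi$. Near each point it is bounded, and Lipschitz in the space variable uniformly in $t$.
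\item[(iii)] For some smooth function $c:J\to(0,\infty)$ we have, almost everywhere on $J\times U$,
\[
\phi_t^*\om=c(t)\,\om_0,\qquad \partial_t\phi_t=(Z+X_{H_t})\circ\phi_t .
\]
\end{itemize}
\end{definition}

The Hamiltonian case is $Z=0$, $c=1$. Note that $\phi_0$ is not required to be smooth.

\section{A no-go example}\label{nogo}

The flows of mollified Hamiltonians need not converge to the given isotopy, even for piecewise linear isotopies of the plane.

\begin{example}\label{stuck}
On $(\R^2,dq\wedge dp)$ let $g=g_2\circ g_1$, where
\[
g_1(q,p)=(q,p+2|q|),\qquad g_2(q,p)=(q+2|p|,p).
\]
The piecewise linear isotopy $\phi_t(x)=g^{-1}(g(x)-(0,t))$ is generated by the first component of $g$,
\[
H(q,p)=q+2\,\bigl|p+2|q|\bigr| .
\]
The gradient of $H$ takes the values $(5,\pm2)$ and $(-3,\pm2)$ on four sectors with vertex $0$. Let $\rho\ge0$ be a test function with mass $3/16$ in each of the first two sectors and mass $5/16$ in each of the other two. Then $\int\rho=1$, and
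\[
H_\eps(y)=\int H(y+\eps u)\rho(u)\,du
\]
has a critical point at $0$ for every $\eps>0$. Thus all the mollified flows fix the origin, whereas $\phi_1(0)\ne0$.
\end{example}

In higher dimensions a trajectory can also slide along the singular set, a phenomenon familiar from differential equations with discontinuous right hand side (\cite{Fi}).

\section{Outline of the construction}\label{preview}

We regard $x=\phi_t^{-1}(y)$ as the \emph{label} of the point $y$ at time $t$. The task is to find smooth Hamiltonians for which the label is nearly constant along \emph{every} trajectory. Mollification achieves this for trajectories that stay away from the singular set. It also provides a uniform bound on the speed of all trajectories, and we will keep this bound throughout. Whatever happens during a set of times of small measure then has little effect on the label.

Suppose that we already have approximations which are accurate off a closed set $K$ in space-time. By (R1) and Baire's theorem, some portion of $K$ lies in a hypersurface. Assume first that the given isotopy crosses this hypersurface transversally. By (R2) and Baire's theorem, on a smaller portion it leaves $K$ with a nearly constant velocity. We interrupt the approximating flow at intervals of length $\tau$, and move all points near this portion with that velocity for a time $\tau^2$. Such an impulse takes a trajectory caught in $K$ to the downstream side of the hypersurface, from where it does not return. Hence it is delayed by at most $2\tau$, and the portion has been removed from $K$.

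To deal with tangencies we approximate, along with the given isotopy, all those in which the labels drift along a Hamiltonian vector field of bounded size. Among $m$ suitably chosen small drifts, at most one is tangent to the hypersurface at any given point. Switching rapidly between the corresponding approximations leaves an error of order $1/m$. Thus every nonempty $K$ can be made smaller, and Zorn's lemma finishes the proof.

\section{Kinematics}\label{kin}

In this section and the next we fix an isotopy as in Definition~\ref{isodef}, an open set $U_0\Subset U$, and an open interval $J_0$ with $[0,1]\subset J_0\Subset J$. We denote the length of $J_0$ by $\ell$ and put
\[
O=J_0\times U_0,\qquad S=O\cap\sing\Phi .
\]
We embed $U$ in some $\R^d$, so that points of $O$ and tangent vectors to $O$ are elements of $\R^{1+d}$.

Let $\cH$ be the set of all $h\in C_c^\infty(U)$ with $\sup|h|+\sup|dh|<1$. Choose a smooth function $\chi$, compactly supported in the image of $\Phi$, which equals $1$ near $\Phi(\overline O)$. For $h\in\cH$ we define
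\[
v_h=\partial_t+X_h,\qquad
H^h(t,y)=\chi(t,y)\bigl(H(t,y)+c(t)\,h(\phi_t^{-1}(y))\bigr),
\]
and extend $H^h$ by zero to $\R\times M$. The functions $H^h$ are bounded, and Lipschitz in $y$, uniformly in $t$ and $h$. By Definition~\ref{isodef}\,(iii),
\begin{equation}\label{push}
\Phi_*v_h=\partial_t+Z+X_{H^h}\qquad\text{almost everywhere on }\Phi(O).
\end{equation}
On $O\setminus S$ the map $\Phi$ is a $C^1$ diffeomorphism onto its image, so the left hand side is continuous on $\Phi(O\setminus S)$. Since $\Phi$ is locally Lipschitz, the number
\[
A=1+\sup\{|\Phi'(z;v_h(z))| : z\in O,\ h\in\cH\}
\]
is finite. For a function $F$ on $J_0\times M$ we set
\[
d_h(F)=\int_{J_0}\sup_M|F_t-H^h_t|\,dt .
\]

\begin{lemma}\label{blocks}
There is a constant $\Lambda$ with the following properties.
\begin{itemize}
\item[(i)] For every $h\in\cH$ there are $F^k\in C_c^\infty(\R\times M)$ such that $|X_{F^k}|\le\Lambda$, $d_h(F^k)\to0$, and $\partial_t+Z+X_{F^k}\to\Phi_*v_h$ locally uniformly on $\Phi(O\setminus S)$.
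\item[(ii)] If $(t,y)\in\Phi(O)$ and $a\in T_yM$ with $|a|\le A$, then there is $G\in C_c^\infty(M)$ with $|X_G|\le\Lambda$ and $Z(y)+X_G(y)=a$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\bar H$ be obtained by mollifying $H^h$ in $t$ at scale $1/k$. Cover the projection of $\operatorname{supp}\chi$ to $M$ by finitely many charts, and choose subordinate cut-off functions $\theta_\alpha\ge0$ with sum $1$ near this projection. Let $\bar H_\alpha$ be the spatial mollification of $\bar H$ at scale $1/k$ in the chart $\alpha$. For large $k$ put $F^k=\sum_\alpha\theta_\alpha\bar H_\alpha$.

The map $t\mapsto H^h_t$ is bounded and measurable with values in the separable Banach space $C_0(M)$. Hence $d_h(\bar H)\to0$. Moreover, $\bar H_\alpha-\bar H=O(1/k)$ uniformly, by the spatial Lipschitz bound. It follows that $d_h(F^k)\to0$ and
\[
dF^k_t=\sum_\alpha\theta_\alpha\,d\bar H_{\alpha,t}+O(1/k).
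\]
Each $d\bar H_{\alpha,t}$ is a space-time mollification of the spatial differential of $H^h$. This gives a bound independent of $h$ and $k$ and, by \eqref{push}, the asserted convergence.

(ii) Choose finitely many functions in $C_c^\infty(M)$ whose Hamiltonian vector fields span the tangent space at each point of the projection of $\Phi(\overline O)$. By compactness, $G$ can be taken to be a linear combination of these with uniformly bounded coefficients.
\end{proof}

The constant $\Lambda$ remains fixed from now on.

\begin{definition}
A \emph{control} is a function $F$ on $J_0\times M$ with $|X_F|\le\Lambda$ which, on each interval of some finite subdivision of $J_0$, agrees with an element of $C_c^\infty(\R\times M)$. A \emph{trajectory} of $F$ is a curve $z(t)=(t,x(t))$ in $O$, defined on a compact interval, such that $y(t)=\phi_t(x(t))$ is an integral curve of $Z+X_F$.
\end{definition}

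Since $\Phi^{-1}$ is locally Lipschitz and $\overline O$ is compact, there is a constant $C$ such that all trajectories of all controls are $C$-Lipschitz. We may also assume $|v_h|\le C$ on $O$ for all $h\in\cH$. The \emph{error} of a $C$-Lipschitz curve $z:[t_0,t_1]\to O$, with $[t_0,t_1]\subset J_0$, is defined as
\[
e_h(z)=\Bigl|z(t_1)-z(t_0)-\int_{t_0}^{t_1}v_h(z(t))\,dt\Bigr| .
\]
We record three elementary properties of such curves.
\begin{itemize}
\item[(E1)] If $z$ is cut into arcs, then $e_h(z)$ is at most the sum of their errors.
\item[(E2)] If $\dot z=v_h(z)$ outside a set of times of measure $\lambda$, then $e_h(z)\le2C\lambda$.
\item[(E3)] For every open cover of a compact set $Q\subset O$ there is a number $p$ such that every such curve in $Q$ can be cut into at most $p$ arcs, each lying in one member of the cover.
\end{itemize}
The last one follows from the Lebesgue number lemma.

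\begin{definition}\label{admdef}
Let $Q\subset O$ be compact. An \emph{$(h,\eps)$-control for $Q$} is a control $F$ such that $d_h(F)\le\eps$, and $e_h(z)\le\eps$ for every trajectory $z$ of $F$ lying in $Q$. An open set $P\subset O$ is called \emph{$h$-admissible} if there is an $(h,\eps)$-control for every compact $Q\subset P$ and every $\eps>0$. It is called \emph{admissible} if it is $h$-admissible for all $h\in\cH$.
\end{definition}

\begin{lemma}\label{start}
The set $O\setminus S$ is admissible. The union of a family of $h$-admissible sets which is totally ordered by inclusion is $h$-admissible.
\end{lemma}

\begin{proof}
Let $F^k$ be as in Lemma~\ref{blocks}\,(i). In a compact set $Q\subset O\setminus S$ its trajectories are integral curves of $\Phi^*(\partial_t+Z+X_{F^k})$, and these fields tend to $v_h$ uniformly on $Q$. This proves the first claim. The second holds because a compact subset of the union lies in one member of the family.
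\end{proof}

\section{Dynamics}\label{dyn}

We now show that $O$ itself is admissible. We begin with the construction of the impulses, which is the only place where (R2) is needed.

\begin{lemma}[Escape]\label{escape}
Let $h\in\cH$, let $B\subset O$ be open, and let $K\subset B$ be nonempty and relatively closed. Suppose that $\sigma\in C^1(B)$ vanishes on $K$ and that $d\sigma(v_h)\ne0$ on $B$. After multiplying $\sigma$ by a constant, there are an open set $D\Subset B$ meeting $K$ and a time independent control $G$ such that
\begin{itemize}
\item[(i)] $d\sigma(v_h)\ge1$ on $D$;
\item[(ii)] if a curve in $D$ starts in $K$, is an integral curve of $v_h$ for a time $\delta\ge0$, and is then a trajectory of $G$ for a time $r>0$, then $\sigma>0$ at its endpoint.
\end{itemize}
\end{lemma}

\begin{proof}
Pick $z_*\in K$, put $w=v_h(z_*)$, and normalize $\sigma$ by $d\sigma_{z_*}(w)=2$. We work in product charts around $z_*$ and $\Phi(z_*)$ with $t$ as first coordinate. On a fixed neighborhood of $z_*$ the map $\Phi$ is $L$-bi-Lipschitz in these coordinates, for some $L\ge1$. Let $\eta>0$ be small, and let $D_*\Subset B$ be a small ball around $z_*$ on which
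\[
|v_h-w|\le\eta,\qquad |d\sigma-d\sigma_{z_*}|\le\eta .
\]
For small $\eta$, (i) holds on $D_*$.

For a spatial vector $a$ with rational coordinates and a large integer $k$, let $K_{a,k}$ be the set of all $z\in K\cap D_*$ such that
\begin{equation}\label{uniform}
|\Phi(z+sw)-\Phi(z)-s(1,a)|\le\eta s\qquad(0\le s\le1/k).
\end{equation}
These sets are closed in the locally compact space $K\cap D_*$, and by (R2) they cover it. By Baire's theorem there are $a$, $k$ and a ball $D\subset D_*$, centered at a point $z_0\in K$, with $K\cap D\subset K_{a,k}$.

Write $\Phi(z_0)=(t_0,y_0)$. The vector $(1,a)$ differs from $\Phi'(z_0;v_h(z_0))$ by at most $(L+1)\eta$. So for small $\eta$ the Riemannian length of $a\in T_{y_0}M$ is at most $A$, and Lemma~\ref{blocks}\,(ii) gives $G$ with $Z(y_0)+X_G(y_0)=a$. Shrink $D$ around $z_0$ until its diameter is less than $1/k$ and $|Z+X_G-a|\le\eta$ on the projection of $\Phi(D)$.

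Consider a curve as in (ii). Denote its initial point by $z_1$, its position after the time $\delta$ by $z_2$, and its endpoint by $z_3$. Since $t$ is one of the coordinates, $s=\delta+r$ is less than $1/k$. We have $|z_2-z_1-\delta w|\le\eta\delta$. Together with \eqref{uniform} and the choice of $G$ this yields
\begin{align*}
|\Phi(z_2)-\Phi(z_1)-\delta(1,a)|&\le(L+1)\eta\delta,\\
|\Phi(z_3)-\Phi(z_2)-r(1,a)|&\le\eta r .
\end{align*}
Using \eqref{uniform} once more we obtain $|\Phi(z_3)-\Phi(z_1+sw)|\le(L+2)\eta s$, and therefore
\[
|z_3-z_1-sw|\le L(L+2)\eta s .
\]
As $\sigma(z_1)=0$, integration of $d\sigma$ over the segment from $z_1$ to $z_3$ gives $\sigma(z_3)\ge(2-C_1\eta)s$. Here $C_1$ depends only on $L$, $w$ and $d\sigma_{z_*}$. Thus (ii) holds for small $\eta$.
\end{proof}

\begin{proposition}[Transversal removal]\label{transversal}
Let $P$ be $h$-admissible and let $B\subset O$ be open. Suppose that $\sigma\in C^1(B)$ vanishes on $B\setminus P$ and that $d\sigma(v_h)\ne0$ on $B$. Then $P\cup B$ is $h$-admissible.
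\end{proposition}

\begin{proof}
By Lemma~\ref{start} and Zorn's lemma we may enlarge $P$ to a maximal $h$-admissible subset of $P\cup B$. This preserves the hypotheses. Suppose that $K=B\setminus P$ is nonempty, and let $D$ and $G$ be given by Lemma~\ref{escape}. We will show that $P\cup D$ is $h$-admissible, which contradicts maximality.

Let $Q\subset P\cup D$ be compact and let $\eps>0$. For small $\tau>0$ we call the intervals $[j\tau,j\tau+\tau^2]$, $j\in\mathbb Z$, \emph{impulse intervals} and the intervals $[j\tau+\tau^2,(j+1)\tau]$ \emph{free intervals}. The impulse intervals occupy a part of $J_0$ of measure $O(\tau)$.

A $C$-Lipschitz curve $z(t)=(t,x(t))$ in $Q$ will be called \emph{ideal} if it is a trajectory of $G$ on the impulse intervals, and satisfies $\dot z=v_h(z)$ at all other times at which $z\in P$. The main point of the proof is the following.

\medskip
\noindent\emph{Claim. If $\tau$ is small enough, the times at which an ideal curve in $D$ lies in $K$ are contained in an interval of length $2\tau$.}
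\medskip

Let $z$ be such a curve and put $f=\sigma\circ z$. During an impulse interval $f$ changes by at most $b=C\tau^2\sup_D|d\sigma|$. Choose $\tau$ so small that $\tau-\tau^2>3b$. Within a free interval we have $f'\ge1$ whenever $z\notin K$, in particular on the open set where $f\ne0$. Consequently, within a free interval,
\begin{itemize}
\item[(a)] once $f\ge0$, it remains so;
\item[(b)] once $f>0$, it increases at rate at least $1$;
\item[(c)] if $f\ge-b$ at the beginning, then $f\ge0$ at the end.
\end{itemize}
Let $t_1$ be the first time at which $z\in K$. We may assume that $z$ is defined up to the time $t_1+2\tau$, since otherwise there is nothing to prove. Let $I$ be the first free interval which begins at or after $t_1$. It begins no later than $t_1+\tau$, so the impulse interval following $I$ ends at a time $t_2\le t_1+2\tau$. As $f(t_1)=0$, (a) shows that $f\ge-b$ at the beginning of $I$, and by (c) we have $f\ge0$ at its end.

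We assert that $f(t_2)>0$. If $z$ meets $K$ during $I$, this follows from Lemma~\ref{escape}\,(ii), applied from the last such time onwards. If it does not, then $f'\ge1$ throughout $I$. In that case $f>2b$ at the end of $I$, and $f(t_2)>b$.

By (b), $f$ now stays positive during the next free interval and exceeds $3b$ at its end. It therefore stays positive during the subsequent impulse interval. By induction $f>0$ at all times after $t_2$. Since $\sigma$ vanishes on $K$, the claim follows.

\medskip
Apply (E3) to the cover of $Q$ by $P$ and $D$. The resulting number $p$ does not depend on $\tau$. By the claim, an ideal arc lying in $P$ or in $D$ satisfies $\dot z=v_h(z)$ outside a set of times of measure $O(\tau)$. By (E1) and (E2) we can thus fix $\tau$ so small that
\begin{equation}\label{idealerror}
e_h(z)\le\eps/2\qquad\text{for every ideal curve }z .
\end{equation}
We may also arrange that the integral of $\sup_M|G-H^h_t|$ over the impulse intervals in $J_0$ is at most $\eps/2$.

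Let $Q_k$ be an increasing sequence of compact subsets of $P$ whose interiors exhaust $P$. Take an $(h,1/k)$-control for $Q_k$ and replace it by $G$ on the impulse intervals. The result is a control $F^k$ with $d_h(F^k)\le1/k+\eps/2$.

For some $k$ it is an $(h,\eps)$-control for $Q$. For otherwise, for all large $k$, there would be trajectories $z_k$ of $F^k$ in $Q$ with $e_h(z_k)>\eps$. By the Arzel\`a--Ascoli theorem a subsequence converges, together with its intervals of definition, to a $C$-Lipschitz curve $z$ in $Q$ with $e_h(z)\ge\eps$. On the impulse intervals, $z$ is a trajectory of $G$. Let $I'$ be a compact interval, interior both to the domain of $z$ and to a free interval, on which $z$ lies in $P$. For large $k$ we have $z_k(I')\subset Q_k$, hence $e_h(z_k|_{I'})\le1/k$. So $e_h(z|_{I'})=0$ for all such $I'$. This means that $z$ is ideal, contradicting \eqref{idealerror}.
\end{proof}

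The next result will allow us to dispense with transversality.

\begin{proposition}[Switching]\label{switch}
Let $P$ be admissible, let $B\subset O$ be open, and let $\sigma\in C^1(B)$ vanish on $B\setminus P$. Suppose that there is $g\in C_c^\infty(U)$ such that, for all $z\in B$ and $h\in\cH$, the function
\[
\lambda\mapsto d\sigma_z(v_h+\lambda X_g)
\]
has at most one zero. Then $P\cup B$ is admissible.
\end{proposition}

\begin{proof}
Fix $h\in\cH$, a compact set $Q\subset P\cup B$ and $\eps>0$. Let $m$ be a large integer and $\mu>0$ a small number. Choose distinct numbers $\lambda_1,\dots,\lambda_m$ so small that the functions $h_j=h+\lambda_jg$ belong to $\cH$ and satisfy
\[
|v_{h_j}-v_h|\le\mu,\qquad |H^{h_j}-H^h|\le\mu .
\]
By Proposition~\ref{transversal} the open set
\[
P_j=P\cup\{z\in B: d\sigma_z(v_{h_j})\ne0\}
\]
is $h_j$-admissible. Each point of $Q$ lies in $P_j$ for all $j$ with at most one exception. Hence $Q$ has a finite cover by open sets $D_i$ such that, for each $i$, we have $D_i\Subset P_j$ for all $j$ with at most one exception. Let $p$ be the number given by (E3) for this cover, and let $Q_j$ be the union of the closures of those $D_i$ for which $D_i\Subset P_j$.

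For $\tau>0$ choose an $(h_j,\tau^2)$-control $F^j$ for $Q_j$. Divide the time axis into intervals of length $\tau$, and assign to them the types $1,\dots,m$ cyclically. Let $F$ be equal to $F^j$ on the intervals of type $j$. Then $F$ is a control, and
\[
d_h(F)\le m\tau^2+\ell\mu .
\]

Let $z$ be a trajectory of $F$ in $Q$, and cut it into at most $p$ arcs, each lying in some $D_i$. An arc of duration $\ell'$ meets at most $\ell'/\tau+2$ of the intervals. It spends a time of at most $\ell'/m+\tau$ in those of the type which is exceptional for $D_i$. Its part in an interval of any other type $j$ is a trajectory of $F^j$ in $Q_j$. The error $e_h$ of this part is therefore at most $\tau^2$ plus $\mu$ times its duration. By (E1) and (E2),
\[
e_h(z)\le2C\Bigl(\frac{\ell}{m}+p\tau\Bigr)+\Bigl(\frac{\ell}{\tau}+2p\Bigr)\tau^2+\ell\mu .
\]
We first choose $m$ and $\mu$, which determines $p$, and then $\tau$. In this way both bounds become smaller than $\eps$.
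\end{proof}

\begin{theorem}\label{all}
The set $O$ is admissible.
\end{theorem}

\begin{proof}
By Lemma~\ref{start} and Zorn's lemma there is a maximal admissible set $P$ containing $O\setminus S$. Suppose that $K=O\setminus P$ is nonempty. It is locally compact and, by (R1), covered by countably many compact subsets of hypersurfaces. By Baire's theorem there are a point $z_0\in K$ and an open neighborhood $B\subset O$ of $z_0$ such that $K\cap B$ lies in a single hypersurface. After shrinking $B$ we find $\sigma\in C^1(B)$ which vanishes on $K\cap B$ and satisfies $d\sigma_{z_0}\ne0$.

If the spatial part of $d\sigma_{z_0}$ is nonzero, choose $g\in C_c^\infty(U)$ with $d\sigma_{z_0}(X_g)\ne0$, and shrink $B$ so that $d\sigma(X_g)\ne0$ on $B$. Otherwise $d\sigma_{z_0}$ is a nonzero multiple of $dt$. Since the fields $X_h$, $h\in\cH$, are uniformly bounded on $U_0$, we can then shrink $B$ so that $d\sigma(v_h)\ne0$ on $B$ for all $h\in\cH$, and we take $g=0$. In both cases Proposition~\ref{switch} shows that $P\cup B$ is admissible. As $z_0\in B\setminus P$, this contradicts maximality.
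\end{proof}

\section{Smoothing}\label{smoothing}

We can now prove the main results, beginning with the one on isotopies.

\begin{theorem}\label{isothm}
Let $\phi_t:U\to M$ be a piecewise regular isotopy generated by $(Z,H)$, and let $Q\subset U$ be compact. Then there are functions $H^k\in C_c^\infty(\R\times M)$ such that the flows $\psi^k_t$ of $Z+X_{H^k}$ are defined on $\phi_0(Q)$ for $0\le t\le1$, and
\begin{itemize}
\item[(i)] $\psi^k_t\circ\phi_0\to\phi_t$ uniformly on $[0,1]\times Q$;
\item[(ii)] $\displaystyle\int_0^1\sup_{\phi_t(Q)}|H^k_t-H_t|\,dt\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose a compact neighborhood $Q'$ of $Q$, and take $U_0\supset Q'$ in Section~\ref{kin}. Let $\eps>0$ be so small that every point of $U$ within distance $\eps$ of $Q$ is interior to $Q'$. By Theorem~\ref{all} there is a $(0,\eps)$-control $F$ for $[0,1]\times Q'$.

For $x\in Q$ let $y(t)$ be the integral curve of $Z+X_F$ with $y(0)=\phi_0(x)$. As long as its label $x(t)=\phi_t^{-1}(y(t))$ is defined and stays in $Q'$, we have $|x(t)-x|\le\eps$, because $v_0=\partial_t$. Hence the label cannot reach the boundary of $Q'$. It follows that $y(t)$ exists on $[0,1]$ and that $|x(t)-x|\le\eps$ there.

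Letting $\eps\to0$ we obtain (i) from the uniform continuity of $\Phi$ on $[0,1]\times Q'$, and (ii) from $d_0(F)\le\eps$. Finally, we mollify each $F$ in $t$ to make it smooth. This changes $F$ arbitrarily little in $L^1([0,1],C^2)$, hence changes its flow arbitrarily little on $\phi_0(Q)$.
\end{proof}

\begin{theorem}\label{embthm}
Let $U\subset(\R^{2n},\om_0)$ be open and convex, let $(M,\om)$ be a symplectic manifold of dimension $2n$, and let $\phi:U\to M$ be a piecewise regular symplectic bi-Lipschitz embedding. Then on every open set $U'\Subset U$ the map $\phi$ is a uniform limit of smooth symplectic embeddings $U'\to M$.

In particular, this holds for every injective piecewise linear map $\phi:U\to\R^{2n}$ whose affine pieces are symplectic.
\end{theorem}

\begin{proof}
By (R1) the singular set has measure zero, so after a translation we may assume $0\in U\setminus\sing\phi$. We replace $M$ by its open subset $\phi(U)$, which is contractible. There is then a smooth vector field $Z$ on $M$ with $d\iota_Z\om=2\om$. The radial field $Z_0(x)=x$ satisfies $d\iota_{Z_0}\om_0=2\om_0$. Hence the locally bounded one-form
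\[
(\phi^{-1})^*(\iota_{Z_0}\om_0)-\iota_Z\om
\]
is closed, and so equals $dR$ for a locally Lipschitz function $R$ on $M$. Equivalently, $\phi_*Z_0=Z+X_R$ almost everywhere.

Choose a compact neighborhood $Q$ of $\overline{U'}$ and an open set $U''$ with $Q\subset U''\Subset U$. For $T>0$ put
\[
\phi_t(x)=\phi\bigl(e^{T(t-1)}x\bigr)\qquad(x\in U'').
\]
By convexity this is defined for $t$ in an open interval containing $[0,1]$. The associated map $\Phi$ is the composition of a diffeomorphism with $\mathrm{id}\times\phi$. Thus $\phi_t$ is a piecewise regular isotopy generated by $(TZ,TR)$, with $c(t)=e^{2T(t-1)}$. Theorem~\ref{isothm} provides smooth flows $\psi_t^k$ with $\psi^k_1\circ\phi_0\to\phi$ uniformly on $Q$. Their generators differ from $TZ$ by Hamiltonian vector fields, so $(\psi^k_1)^*\om=e^{2T}\om$.

Let $j$ be a smooth symplectic embedding of a neighborhood of $0$ into $M$ with $j(0)=\phi(0)$ and $Dj(0)=D\phi(0)$. Then
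\[
\xi_T(x)=e^T\phi^{-1}\bigl(j(e^{-T}x)\bigr)
\]
tends to $x$ uniformly on $U'$ as $T\to\infty$. For large $T$ we therefore have $\xi_T(U')\subset Q$, and the maps
\[
f_k(x)=\psi^k_1\bigl(j(e^{-T}x)\bigr)=\psi^k_1\circ\phi_0\bigl(\xi_T(x)\bigr)
\]
are defined on $U'$. By the first expression they are smooth embeddings with $f_k^*\om=\om_0$. By the second they converge uniformly to $\phi\circ\xi_T$ as $k\to\infty$. Since $\phi\circ\xi_T\to\phi$ uniformly on $U'$, the theorem follows.
\end{proof}

Thus singularities of the above type give no additional freedom in embedding and packing problems for convex domains.

\begin{corollary}\label{embcor}
Let $U_1,\dots,U_N\subset\R^{2n}$ be open and convex. If their disjoint union has a piecewise regular symplectic bi-Lipschitz embedding into $M$, then for all open $U_i'\Subset U_i$ the disjoint union of the $U_i'$ has a smooth symplectic embedding into $M$.
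\end{corollary}

\begin{proof}
The images of the sets $\overline{U_i'}$ are compact and disjoint. Hence sufficiently close approximations on the $U_i'$ have disjoint images.
\end{proof}

For instance, Gromov's non-squeezing theorem (\cite{Gr}) carries over to such embeddings. So does the Eliashberg--Gromov theorem.

\begin{corollary}\label{EGcor}
Let $\phi_k:U\to\R^{2n}$ be piecewise regular symplectic bi-Lipschitz embeddings of an open set $U\subset\R^{2n}$ which converge locally uniformly to a map $\phi$. Then $D\phi(x)$ is symplectic at every point $x$ at which $\phi$ is differentiable.
\end{corollary}

\begin{proof}
By Theorem~\ref{embthm}, on a small ball around $x$ the map $\phi$ is a uniform limit of smooth symplectic embeddings. For such limits the assertion is proved in \cite[Sec.~2.2]{HZ}.
\end{proof}

Following \cite{OM}, a path of homeomorphisms of a closed symplectic manifold is called a \emph{continuous Hamiltonian flow generated by $H$} if it is a uniform limit of smooth Hamiltonian flows whose Hamiltonians tend to $H$ in $L^1([0,1],C^0(M))$.

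\begin{corollary}\label{hameo}
Let $(M,\om)$ be a closed symplectic manifold.
\begin{itemize}
\item[(i)] Every piecewise regular isotopy of $M$ generated by $(0,H)$ and starting at the identity is a continuous Hamiltonian flow generated by $H$.
\item[(ii)] Let $\phi$ be a piecewise regular symplectic bi-Lipschitz homeomorphism of $M$, and let $\theta_t$ be the flow of a smooth Hamiltonian $h_t$. Then $\phi\circ\theta_t\circ\phi^{-1}$ is a continuous Hamiltonian flow generated by $h_t\circ\phi^{-1}$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{isothm} with $Q=U=M$ and $Z=0$, in case (ii) to the isotopy $\phi_t=\phi\circ\theta_t$.
\end{proof}

\begin{remark}
(i) Theorem~\ref{embthm} applies near every point to the transition maps of a piecewise linear symplectic atlas. Such an atlas is therefore a $C^0$ symplectic atlas, in the sense that its transition maps are locally uniform limits of smooth symplectic embeddings.

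(ii) The construction gives no bound on the derivatives of the approximating maps. For an arbitrary symplectic bi-Lipschitz embedding the singular set may be the whole domain, and the one-sided derivatives used in Lemma~\ref{escape} need not exist at every point. Whether Theorem~\ref{embthm} holds in that generality is left open.
\end{remark}

\end{document}
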